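\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\rr}{\mathfrak r}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jdim}{Jdim}
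\DeclareMathOperator{\ord}{ord}

\title{Divisorial Contractions and Growth of Deformation Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected union of crepant rational curves in a smooth threefold is formally a fibre of a divisor-to-curve contraction exactly when its noncommutative deformation algebra is infinite dimensional of linear growth, as predicted by Brown and Wemyss. In any dimension, we prove that a curve with rational neighbourhood is formally a fibre exactly when its deformation algebra satisfies a polynomial identity. The proofs realize infinite dimensional modules as towers of sheaves and compare their size with the growth of the algebra.
\end{abstract}

\maketitle

\section*{Introduction}

Deciding whether a curve in a variety can be collapsed to a point is among the oldest problems of birational geometry. On a smooth surface the answer is numerical. By Artin \cite{Artin}, a connected configuration of $(-2)$-curves contracts if and only if its dual graph is Dynkin. Representation theory singles out the same graphs, as those whose preprojective algebra is finite dimensional.

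Dimension three is harder. A rigid rational curve in a Calabi-Yau threefold need not contract \cite{Clemens}. A curve which does contract can do so in two ways: it may be the whole exceptional locus, or it may be one fibre of a divisor which is collapsed onto a curve. Donovan and Wemyss \cite{DW} showed that, once a contraction is given, the two cases are distinguished by the algebra $\Lambda$ of noncommutative deformations of the components. For Calabi-Yau threefolds this algebra is the zeroth homology of a 3-Calabi-Yau dg algebra, which in the projective case is a Ginzburg algebra \cite{HK}.

The algebra $\Lambda$ exists whether or not the curve contracts. Brown and Wemyss proposed that its growth decides the matter, with finite dimension corresponding to flops and linear growth to divisor-to-curve contractions; see \cite{BW1,BW3}, and \cite[\S1.5]{BW2} for the finite dimensional case. Earlier criteria treat $(0,-2)$-curves \cite{Reid}, nonsingular curves \cite{Jimenez}, and chains of curves of length one whose neighbourhood is assumed to be rational \cite{Zerger}. The recent papers \cite{BW4,Wemyss} classify contractions of a single curve and construct explicit models. Here we prove the prediction for linear growth, with any number of components.

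Our strategy resembles Hermes' computation of the homology of acyclic Ginzburg algebras \cite{Hermes}. He realizes the projective modules in a concrete derived category, where they are assembled by iterated cones along the orbit of a translation functor. The non-Dynkin case is then recognized by the orbit never leaving the module category. For us the concrete objects are sheaves on thickenings of the curve. The non-Dynkin case is the presence of a curve of genus one, and the translation is tensor product with its conormal bundle. The tower assembled along this orbit turns out to be too large for an algebra of linear growth.

\subsection{Results}
The ground field $k$ is algebraically closed of characteristic $0$. Let $Y$ be a separated $k$-scheme of finite type, and let $C\subset Y$ be a connected reduced union of finitely many distinct curves $C_i\cong\mathbb P^1$. Write $I$ for the ideal of $C$ and $\widehat Y$ for the completion of $Y$ along $C$. If $Y$ is smooth, $C$ is \emph{crepant} when $\omega_Y$ has degree $0$ on every $C_i$.

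\begin{definition}
A \emph{contraction} of $C$ is a projective morphism $f:X\to\Spec R$, together with an isomorphism between $\widehat Y$ and the completion of $X$ along the closed fibre. Here $R=H^0(\OO_X)$ is a complete local noetherian $k$-algebra with residue field $k$. We do not require $f$ to be birational. The contraction is \emph{rational} if $H^1(\OO_X)=0$.
\end{definition}

Let $\Lambda$ be the noncommutative deformation algebra of the sheaves $S_i=\OO_{C_i}(-1)$, and let $\rr$ be its radical. As in \cite{BW1}, growth is measured by
$$\Jdim\Lambda=\inf\{s\geq0:\dim\Lambda/\rr^n=O(n^s)\}.$$

\begin{thmA}[Corollary \ref{cor:main}]
If $C$ is crepant in a smooth threefold, the following are equivalent:
\begin{enumerate}
\item $C$ has a birational contraction,
\item $\Jdim\Lambda\leq1$,
\item $\Jdim\Lambda<2$.
\end{enumerate}
The contraction collapses a divisor onto a curve if and only if $\Jdim\Lambda=1$.
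\end{thmA}

\begin{remark}
Finite dimensional algebras appear in Theorem A only as the degenerate case; our subject is the infinite dimensional one. All statements concern the formal neighbourhood of $C$, and we make no claim about contracting $Y$ globally.
\end{remark}

One half of the proof works in every dimension and with arbitrary singularities. A \emph{thickening} is a nonempty closed subscheme $Z\subset Y$ supported in $C$. The curve $C$ has \emph{rational neighbourhood} if $H^1(\OO_Z)=0$ for every thickening. An algebra is \emph{PI} if it satisfies a polynomial identity.

\begin{thmB}[Theorem \ref{thm:PI}]
The curve $C$ has a rational contraction if and only if it has rational neighbourhood and $\Lambda$ is PI. In that case $\Lambda$ is a finite $R$-algebra, and $\Jdim\Lambda$ is the dimension of the locus over which the fibres are curves.
\end{thmB}

Example \ref{ex:pinched} shows that a rational neighbourhood alone does not suffice. The other half of the proof is special to crepant curves in threefolds.

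\begin{thmC}[Theorem \ref{thm:rational}]
If $C$ is crepant in a smooth threefold and $\Jdim\Lambda<2$, then $C$ has rational neighbourhood.
\end{thmC}

\subsection{Outline of the paper}
Section \ref{sec:def} sets up the dictionary between modules and sheaves. Section \ref{sec:growth} is purely algebraic. It produces one-parameter families of modules, and limits the extensions between them when the growth is linear.

Section \ref{sec:zero} proves Theorem B. In Section \ref{sec:one} we extract a curve of genus one from any neighbourhood which is not rational, and obtain a family of modules from its Picard group. Section \ref{sec:three} applies the bounds of Section \ref{sec:growth} to this family and proves Theorems C and A.

\section{Deformation algebras and families}\label{sec:def}

We collect here the properties of $\Lambda$ that will be needed.

\subsection{Modules and sheaves}
Sheaves supported in $C$ have no $H^2$. Hence $H^1$ is right exact on them, and line bundles extend over nilpotent thickenings. In particular $\widehat Y$ carries a line bundle of degree $1$ on each $C_i$. Twisting by it shows that the collections $\{S_i\}$ and $\{\OO_{C_i}\}$ have the same deformation algebra.

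Let $\FF$ be the category of iterated extensions of the $S_i$. Its objects are \emph{acyclic}, meaning that all their cohomology vanishes. As $\Hom(S_i,S_j)$ is $k$ for $i=j$ and $0$ otherwise, $\FF$ is an exact abelian subcategory of $\operatorname{coh}Y$ with simple objects $S_i$. There is an equivalence
$$\Phi:\operatorname{fd}\Lambda\xrightarrow{\sim}\FF$$
from the category of finite dimensional modules, and $\Lambda$ is a quotient of the completed path algebra of a finite quiver by a closed ideal. See \cite{Kawamata}, \cite[\S6]{Toda} and \cite{BB1}. By \cite{Gabriel} this equivalence determines the basic pseudocompact algebra $\Lambda$, so it may be taken as the definition. We use left modules.

A pseudocompact module $V$ is finitely generated if its continuous maps to the simple modules form finite dimensional spaces. In that case its topology is $\rr$-adic and its open submodules are finitely generated. Continuous maps between pseudocompact modules have closed image, and continuous injections are embeddings.

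\subsection{Families}
Let $(T,\nn)$ be a power series ring over $k$ in finitely many variables. A \emph{$T$-family} is a $\Lambda\otimes T$-module $M$ which is free of finite rank over $T$. Its \emph{generic fibre} is $M\otimes_T\operatorname{Frac}T$. If the rank is $s$, then
\begin{equation}\label{eq:speed}
\rr^{sn}M\subseteq\nn^nM\qquad(n\geq0).
\end{equation}
We reserve the letters $D=k[[t]]$ and $K=k((t))$.

\begin{lemma}\label{lem:families}
There is a $T$-linear equivalence $\Phi_T$ from $T$-families to $T$-flat coherent sheaves on $Y_T$ which have proper support and closed fibre in $\FF$. It is compatible with short exact sequences and with local base change. Moreover:
\begin{enumerate}
\item a short exact sequence splits generically on one side if and only if it does on the other;
\item an iterated extension of generic fibres of such sheaves is the generic fibre of an iterated extension of the sheaves themselves.
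\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Phi$ identifies objects with an action of $T/\nn^n$ on the two sides. It commutes with tensoring by $T$-modules of finite length, so it respects flatness and base change. A flat sheaf over $T/\nn^n$ with closed fibre in $\FF$ lies in $\FF$.

Now pass to the limit by Grothendieck's existence theorem \cite[5.1.4]{EGA}. Flatness of the limit follows from the local criterion, and exactness of a short complex of flat objects can be checked on the closed fibre. Statements (1) and (2) follow by clearing denominators in $\Hom$ and $\Ext^1$.
\end{proof}

\begin{lemma}\label{lem:ann}
Let $N$ and $M$ be $D$-families, and let $\pp\subset\Lambda$ be the annihilator of $N$. Suppose an ideal $J\subset\OO_Y$ kills $\Phi_D(N)$. If $\pp^hM=0$, then $J^h$ kills $\Phi_D(M)$.
\end{lemma}

\begin{proof}
The module $\Lambda/\pp$ is a closed submodule of a finite sum of copies of $N$. So every finite dimensional $\Lambda/\pp$-module is a subquotient of a sum of copies of some $N/t^nN$, and $J$ kills the corresponding sheaf. Hence $J^h$ kills $\Phi(M/t^nM)$ for all $n$.
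\end{proof}

\section{Algebras of linear growth}\label{sec:growth}

Finitely generated algebras of linear growth are PI \cite{SSW}. That theorem applies to $\operatorname{gr}\Lambda$ but not to the complete algebra $\Lambda$, so we construct the representations we need directly.

\subsection{Existence of families}
Order the words of each length in the arrows lexicographically. A word is \emph{normal} if its class in $\operatorname{gr}\Lambda$ is not a combination of smaller words. Normal words give a basis in positive degrees and are closed under taking subwords.

If $\Jdim\Lambda<2$, then for some $d\geq1$ there are at most $d$ normal words of length $d$. By Bergman's lemma \cite[Lemma 2.4]{KL}, a set of words closed under subwords with this property has boundedly many words of each length. So there is an integer $\kappa$ with
\begin{equation}\label{eq:bounded}
\dim\rr^n/\rr^{n+1}\leq\kappa\qquad(n\geq0).
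\end{equation}
We will also use Rowen's theorem \cite{Rowen}: every nonzero ideal of a prime PI ring contains a nonzero central element.

\begin{lemma}\label{lem:PIquotient}
Suppose $\Jdim\Lambda<2$, and let $V$ be a finitely generated pseudocompact module of infinite dimension. Then $V$ has an infinite dimensional pseudocompact quotient on which $\Lambda$ acts through a PI algebra.
\end{lemma}

\begin{proof}
Choose generators $v_j$, and define normal expressions $wv_j$ in $\operatorname{gr}V$ as above, treating $v_j$ as a last letter. Terminal segments of a normal expression $wv_j$ are normal, and the subwords of $w$ are normal words. By K\"onig's lemma there is a left infinite expression whose terminal segments are all normal. It has boundedly many subwords of each length, so it is eventually periodic by the Morse--Hedlund theorem \cite{MH}. Writing $\ord$ for $\rr$-adic order, we obtain a word $z$ of some length $d\geq1$ and a nonzero $v\in V$ with
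$$\ord(z^nv)=nd+\ord(v)\qquad(n\geq0).$$

For $x\in V$ the sequence $\ord(z^nx)-nd$ is nondecreasing. Let $\nu(x)\in\mathbb N\cup\{\infty\}$ be its limit, and let $F^m$ be the subspace where $\nu\geq m$. Then $\nu(zx)=\nu(x)+d$. Suppose that finitely many elements of $F^m$ are independent modulo $F^{m+1}$. For large $n$, their products with $z^n$ are independent in $\operatorname{gr}_{nd+m}V$. So the dimensions of the spaces $F^m/F^{m+1}$ are bounded, by \eqref{eq:bounded}.

As $z$ acts injectively on $\bigoplus_m F^m/F^{m+1}$, this is a free $k[z]$-module of finite rank. Hence $V^\flat=\varprojlim V/F^m$ is free of finite rank over $D$, with $t$ acting as $z$. The class of $v$ in $V^\flat$ is nonzero.

Apply the same construction, with the same $z$, to the module $\Lambda$. Right multiplication does not decrease $\nu$. So $\Lambda^\flat$ is a right $\Lambda$-module, and each $x\in V$ gives a $D$-linear map $\theta(x):\Lambda^\flat\to V^\flat$, $a\mapsto ax$. This defines a homomorphism
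$$\theta:V\to\Hom_D(\Lambda^\flat,V^\flat)$$
to a $D$-family, which is continuous by \eqref{eq:speed}. Its image is infinite dimensional, since $\theta(z^nv)(1)=t^nv$. On this image $\Lambda$ acts through an algebra of matrices over $D$.
\end{proof}

\begin{proposition}\label{prop:subquotient}
Suppose that $\Lambda$ is PI or that $\Jdim\Lambda<2$. Let $V$ be a finitely generated pseudocompact module of infinite dimension. Then there are closed submodules $V''\subset V'\subseteq V$, with $V'$ open, such that $V'/V''$ is the underlying pseudocompact module of a nonzero $D$-family.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:PIquotient} we may assume that $\Lambda$ acts on $V$ through a PI algebra. Suppose that the closure of the union of a chain of closed submodules is open. Then it is finitely generated, so it belongs to the chain by Nakayama's lemma. Zorn's lemma therefore gives a maximal closed submodule of infinite codimension. After factoring it out, every nonzero closed submodule of $V$ is open.

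Let $\pp$ be the ideal of elements which kill $\rr^nV$ for some $n$. We claim that $\pp$ is prime. If $x\Lambda y\subseteq\pp$, then $\Lambda$ is the increasing union of the closed subspaces $\{a:xay\rr^nV=0\}$. By Baire's theorem one of them is open, hence of finite codimension. So $x\Lambda y\rr^nV=0$ for large $n$. If $y\notin\pp$, the closed submodule generated by $y\rr^nV$ is nonzero and hence open. Thus $x\in\pp$.

Since $V$ is infinite dimensional, some arrow lies outside $\pp$. By Rowen's theorem there is $c\in\rr\setminus\pp$ which is central modulo $\pp$. Choose $n$ so that the commutators of $c$ with the vertices and arrows kill $M=\rr^nV$. Then $c$ acts on $M$ as a module endomorphism. Its kernel is not open, so it is zero. Its image is nonzero, so it is open. As $c^mM\subseteq\rr^mM$ for all $m$, the module $M$ is free of finite rank over $k[[c]]$.
\end{proof}

\subsection{Extensions between families}
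Fix a $D$-family $N$ of rank $r$ such that $N_K$ is absolutely simple and $\rr N\neq0$. Let $\pp$ be its annihilator. A \emph{twist} of $N$ is its base change along a $k$-automorphism of $D$. Put $T=k[[t,t']]$ and $K'=\operatorname{Frac}T$. Let $N_t$ and $N_{t'}$ be the base changes of $N$ to $K'$ along $t\mapsto t$ and $t\mapsto t'$.

\begin{proposition}\label{prop:growth}
Suppose $\Jdim\Lambda<2$.
\begin{enumerate}
\item Let $M$ be a $T$-family whose generic fibre has a composition series with factors $(N_{t'},N_t)$ or $(N_{t'},S,N_t)$, listed from the bottom, where $\rr S=0$. Then one of the extensions between consecutive factors splits.
\item There is an integer $h$ such that $\pp^h$ kills every iterated extension of twists of $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ring $\Lambda/\pp$ spans $M_r(K)$ over $K$, so it is prime and PI. By Rowen's theorem some $c\in\rr$ acts on $N$ as a nonzero scalar $\gamma(t)\in D$. The order $e$ of $\gamma$ is positive by \eqref{eq:speed}.

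(1) Suppose that none of these extensions splits. Then no proper submodule of $M_{K'}$ surjects onto $N_t$. Let $\pi$ and $\pi'$ be the projections onto the generalized eigenspaces of $c$ for $\gamma(t)$ and $\gamma(t')$. Each of these eigenvalues belongs to just one composition factor, so $c\pi=\gamma(t)\pi$ and $\pi'c=\gamma(t')\pi'$. The image of $\pi$ generates $M_{K'}$, so $\pi'x\pi\neq0$ for some $x\in\Lambda$.

Take a matrix coefficient of $y\mapsto\pi'y\pi$ which is nonzero at $x$, and clear denominators. This gives a $T$-linear map $\lambda:\End_T(M)\to T$ with
$$\lambda(c^axc^b)=\gamma(t')^a\gamma(t)^b\lambda(x)\neq0.$$
These series have linearly independent initial forms. So those with $e(a+b)+\ord_\nn\lambda(x)<n$ are independent modulo $\nn^n$. If $M$ has rank $s$, then $\lambda(\rr^{sn})\subseteq\nn^n$ by \eqref{eq:speed}. Hence $\dim\Lambda/\rr^{sn}$ grows at least quadratically, a contradiction.

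(2) Let $M$ be such an extension. In a suitable basis $\Lambda$ acts by block triangular matrices, with twists of $N$ on the diagonal. Conjugate by powers of $t$ so that all off-diagonal blocks are divisible by $t^e$. This does not change the annihilator. Now $\rr^rM\subseteq tM$, and $c$ acts as $t^e$ times an invertible matrix over $D$.

Under left multiplication $E=\End_D(M)$ is therefore a free $k[[c]]$-module of finite rank, and $\rr^{ren}$ maps into $t^{en}E=c^nE$. Let $q$ be the $k[[c]]$-rank of the image of $\Lambda$ in $E$. The image of $\Lambda$ in $E/c^nE$ has dimension $qn-O(1)$. So \eqref{eq:bounded} gives $q\leq\kappa re$, a bound independent of $M$.

The image $\bar\pp$ of $\pp$ in $E$ is nilpotent. Suppose $\bar\pp^a$ and $\bar\pp^{a+1}$ have the same $k[[c]]$-rank. Then $c^m\bar\pp^a\subseteq\bar\pp^{a+1}$ for some $m$. As $c$ is invertible over $K$, the two have the same $K$-span, and nilpotence forces $\bar\pp^a=0$. Thus the ranks decrease strictly until they vanish, and we may take $h=\kappa re$.
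\end{proof}

\section{Rational neighbourhoods}\label{sec:zero}

We attach to a rational neighbourhood a module whose finite dimensional quotients are the candidates for the scheme theoretic fibre. A contraction exists as soon as there is a largest candidate.

\subsection{Acyclic sheaves}
A projective $k$-scheme $Z$ of dimension at most one has \emph{genus zero} if $H^1(\OO_Z)=0$. The following construction is due to Van den Bergh \cite{VdB} and Bodzenta--Bondal \cite{BB2}. Lemma \ref{lem:acyclic} and Proposition \ref{prop:finite} are versions of their results and of \cite{DW}; we include proofs in the generality we need.

\begin{construction}\label{con:P}
Let $X$ be projective over a noetherian ring, with fibres of dimension at most one and $H^1(\OO_X)=0$. Globally generated coherent sheaves then have no $H^1$. The image of a map between acyclic sheaves is acyclic, so acyclic sheaves form an abelian category.

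Given a line bundle $L$, a set of generators of $H^1(L^{-1})$ defines an extension
$$0\to L^{-1}\to P\to\OO_X^a\to0$$
with $H^1(P)=0$. Let $P'\subseteq P$ be the subsheaf generated by global sections. Then $\bar P=P/P'$ is acyclic, and for acyclic $M$ we have
$$\Hom(\bar P,M)=\Hom(P,M)=H^0(L\otimes M).$$
\end{construction}

\begin{lemma}\label{lem:acyclic}
If $Z$ has genus zero, every acyclic coherent sheaf on $Z$ is an iterated extension of the sheaves $\OO(-1)$ on the reduced one-dimensional components of $Z$.
\end{lemma}

\begin{proof}
These components have genus zero, so they are copies of $\mathbb P^1$. Acyclic sheaves are pure of dimension one, so they form a length category. Let $M$ be a simple object. Replacing $Z$ by the support of $M$, we may assume that $Z$ is connected and Cohen--Macaulay.

Choose a component $Z_1$ and an effective Cartier divisor $\Delta$ of degree $1$ on $Z_1$ which misses the other components. Apply Construction \ref{con:P} to $L=\OO(\Delta)$. On acyclic sheaves $H^0(L\otimes-)$ is exact and equals $H^0(L|_\Delta\otimes-)$. Hence $\bar P$ is projective, and it maps onto both $M$ and $\OO_{Z_1}(-1)$. It suffices to show that $\End(\bar P)$ is local.

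The bundle $P^\vee$ is globally generated, and its degrees on the components sum to $1$. A globally generated bundle with all degrees zero is trivial. Indeed, sections forming a basis at one point have a nowhere vanishing determinant, because $Z$ is connected. So $P=P_1\oplus\OO^b$ with $P_1$ indecomposable, and $\bar P=P_1/P_1'$. Since $H^1(P_1^\vee\otimes P_1')=0$, the local ring $\End(P_1)$ surjects onto $\End(\bar P)$.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $f:X\to\Spec R$ be a rational contraction of $C$. Then $C$ has rational neighbourhood and $\Lambda$ is a finite $R$-algebra. Its support is the locus $\Sigma$ over which the fibres are curves, and $\Jdim\Lambda=\dim\Sigma$.
\end{proposition}

\begin{proof}
All fibres have dimension at most one, so every quotient of $\OO_X$ has $H^1=0$. By the existence theorem $X$ has a line bundle $L$ of degree $1$ on each $C_i$, and it is ample. Apply Construction \ref{con:P} to $L$, and let $\mm$ be the maximal ideal of $R$.

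Each $\bar P/\mm^n\bar P$ is the cokernel of a map of acyclic sheaves, so it lies in $\FF$ by Lemma \ref{lem:acyclic}. These sheaves pro-represent the functor $H^0(L\otimes-)$ on $\FF$, which is exact and takes each $S_i$ to $k$. So they correspond to the free module $\Lambda$. By the theorem on formal functions $\Lambda^{\mathrm{op}}\cong\End_X(\bar P)$. This is a finite $R$-algebra with support $f(\operatorname{Supp}\bar P)$.

Off $\Sigma$ the map $f$ is finite, so the acyclic sheaf $\bar P$ vanishes there. If $\bar P$ vanishes on a fibre, then $\det P=L^{-1}$ is globally generated on it, so the fibre is finite. Thus the support is $\Sigma$. Finally $\rr^a\subseteq\mm\Lambda\subseteq\rr$ for some $a$, and the Hilbert--Samuel theorem gives $\Jdim\Lambda=\dim\Sigma$.
\end{proof}

\subsection{The fibre module}
In this subsection $C$ has rational neighbourhood. Let $J\subseteq I$ be the ideal of a thickening. Then $H^1(I/J)=0$, because $H^0(\OO_Y/J)$ surjects onto $H^0(\OO_C)=k$. Call $J$ \emph{admissible} if also $H^0(I/J)=0$. By Lemma \ref{lem:acyclic} this is equivalent to $I/J\in\FF$.

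The kernel of any map from $I$ to an object of $\FF$ is admissible. In particular admissible ideals are closed under finite intersection, and we define the \emph{fibre module}
$$V=\varprojlim_{J\text{ admissible}}\Phi^{-1}(I/J).$$
Its open submodules correspond to the admissible ideals. It is finitely generated, since the spaces $\Hom(I,S_i)$ are finite dimensional.

\begin{lemma}\label{lem:contract}
If $V$ is finite dimensional, then $C$ has a rational contraction.
\end{lemma}

\begin{proof}
There is a smallest admissible ideal $J$. Let $J'/J^2\subseteq I/J^2$ be the subsheaf generated by global sections. It has no $H^1$, so $H^0(I/J')=0$ and $J'$ is admissible. Also $J'\subseteq J$, since $H^0(I/J)=0$. Thus $J'=J$.

Every $J^n/J^{n+1}$ is therefore globally generated and has no $H^1$. So generating sections of $J/J^2$ lift to functions $x_1,\dots,x_m$ on $\widehat Y$, which generate an ideal of definition. They define a proper adic morphism $\widehat Y\to\operatorname{Spf}k[[x_1,\dots,x_m]]$. As $\widehat Y$ has a line bundle which is ample on $C$, this morphism is the completion of a projective one \cite[5.4.5]{EGA}. Its Stein factorization is a contraction of $C$, and it is rational by the theorem on formal functions.
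\end{proof}

\begin{lemma}\label{lem:stable}
Let $J_0\supseteq J_1\supseteq\cdots$ be admissible ideals. For each $m\geq1$, the chain $J_n+I^m$ is eventually constant.
\end{lemma}

\begin{proof}
We have $\chi(\OO/J_n)=1$, and $\chi(\OO/(J_n\cap I^m))\geq1$ since the neighbourhood is rational. The exact sequence
$$0\to\OO/(J_n\cap I^m)\to\OO/J_n\oplus\OO/I^m\to\OO/(J_n+I^m)\to0$$
gives $\chi(\OO/(J_n+I^m))\leq\chi(\OO/I^m)$. The lengths of $\OO/(J_n+I^m)$ at the generic points of $C$ are eventually constant. From then on, each strict inclusion in the chain increases the Euler characteristic.
\end{proof}

\begin{proposition}\label{prop:nofamily}
If $\Lambda$ is PI or $\Jdim\Lambda<2$, then $V$ is finite dimensional.
\end{proposition}

\begin{proof}
Otherwise Proposition \ref{prop:subquotient} gives a nonzero $D$-family $M=V'/V''$. The preimages of the submodules $t^nM$ give admissible ideals $J_n$ with $J_0/J_n=\Phi(M/t^nM)$. We will show that some power of $t$ acts as multiplication by a global section.

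Let $H_m$ be the eventual value of $J_n+I^m$. Then $H_{m+1}+I^m=H_m$, and the chains $(H_m)$ and $(J_n)$ are cofinal. On an affine open set $\Spec A\subseteq Y$, the ring
$$B=\varprojlim A/J_n=\varprojlim A/H_m$$
is therefore a quotient of the $I$-adic completion of $A$. So $B$ is noetherian and its topology is $I$-adic.

The ideal $\bb=\varprojlim J_0/J_n$ of $B$ contains a power of $IB$. The parameter $t$ acts on $\bb$ as an injective $B$-linear map, and $t^a\bb$ maps to zero in $A/J_a$. Hence for each $m$ we have $t^a\bb\subseteq I^mB$ when $a$ is large. Embed $E=\End_B(\bb)$ in a finite free $B$-module by evaluating at generators. The Artin--Rees lemma then gives $t^a\in\bb E$ for large $a$.

Write $t^a=\sum b_j\phi_j$ with $b_j\in\bb$ and $\phi_j\in E$. For $x\in\bb$ we get
$$t^ax=\sum\phi_j(b_jx)=bx,\qquad\text{where }b=\sum\phi_j(b_j)\in\bb.$$
The element $b\in\bb$ with this property is unique. Indeed, if $b'\in\bb$ kills $\bb$, then $t^ab'=bb'=0$, so $b'=0$.

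Choose one $a$ for a finite affine cover of $Y$. The identity $t^a=b$ holds on each sheaf $J_0/J_n$, so it restricts to smaller affine open sets. By uniqueness the local elements $b$ glue to an element of $\varprojlim H^0(J_0/J_n)=0$. Thus $t^a$ kills $M/t^{a+1}M$, a contradiction.
\end{proof}

\subsection{The contraction criterion}

\begin{theorem}\label{thm:PI}
The curve $C$ has a rational contraction if and only if it has rational neighbourhood and $\Lambda$ is PI. These conditions hold whenever $C$ has rational neighbourhood and $\Jdim\Lambda<2$. They imply that $\Lambda$ is a finite $R$-algebra with $\Jdim\Lambda=\dim\Sigma$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:nofamily} and Lemma \ref{lem:contract} produce the contraction. The rest is Proposition \ref{prop:finite}, since a finite algebra over a commutative ring is PI.
\end{proof}

\begin{example}\label{ex:pinched}
Let $\pi:E\to\mathbb P^1$ be a double cover by an elliptic curve, and let $\xi\in\operatorname{Pic}^0E$ have infinite order. Let $Y$ be the relative spectrum of
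$$\OO_{\mathbb P^1}\oplus\bigoplus_{n\geq1}\pi_*\xi^n,$$
with zero section $C$. This surface is the total space of $\xi^{-1}$ pinched along $\pi$. Each $\pi_*\xi^n$ is acyclic, so $C$ has rational neighbourhood. But $H^0(\OO_{\widehat Y})=k$, so $C$ has no contraction.
\end{example}

\section{Curves of genus one}\label{sec:one}

Throughout this section the neighbourhood of $C$ is \emph{not} rational. We construct an analogue of Laufer's minimally elliptic cycle \cite{Laufer}. It plays the part of an extended Dynkin subgraph of a non-Dynkin graph.

\subsection{A minimal curve}
A \emph{partial normalization} of a Cohen--Macaulay curve $W$ is the spectrum of a coherent $\OO_W$-subalgebra of its sheaf of total fractions.

\begin{lemma}\label{lem:W}
There is a projective Cohen--Macaulay curve $W$, with a finite map $j:W\to Y$ whose image lies in $C$, such that:
\begin{enumerate}
\item $j$ is a closed immersion over the complement of a finite set,
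\item $H^0(\OO_W)=k$ and $\omega_W\cong\OO_W$,
\item every closed subscheme or partial normalization $W'\neq W$ has genus zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the curves $W$ satisfying (1) with $g=h^1(\OO_W)>0$. One is obtained by removing the zero-dimensional associated points from a suitable thickening. Choose $W$ so that the sum of the generic lengths of $\OO_W$ is least, and then so that $g$ is least.

By the first choice, proper closed subschemes of $W$ have genus zero. By duality, every nonzero section of $\omega_W$ then has zero annihilator. So $H^0(\OO_W)$ is a domain, and equals $k$.

Suppose $g\geq2$. The curve $W$ is not $\mathbb P^1$, so it has a nonregular closed point, with maximal ideal $\mm$. The finite commutative algebra $\End(\mm)/\mm$ is larger than $k$, so it has a two-dimensional subalgebra. This gives a partial normalization $W'$ with $\OO_{W'}/\OO_W$ of length one. Then $h^1(\OO_{W'})\geq g-1>0$, so the previous paragraph applies to $W'$ and gives $h^0(\OO_{W'})=1$. Hence $h^1(\OO_{W'})=g-1$, contrary to the second choice.

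Thus $g=1$. A nonzero section $\OO_W\to\omega_W$ is an injection between sheaves with the same generic lengths and Euler characteristic, so it is an isomorphism. For (3), the sheaf $\mathcal Hom(\OO_{W'},\omega_W)$ is a proper ideal of $\OO_W$. It has no nonzero sections, so $H^1(\OO_{W'})=0$ by duality.
\end{proof}

The reduced components of $W$, and of its partial normalizations, map isomorphically onto curves $C_i$. We denote them by the same symbols.

\subsection{The orbit of the Picard group}
Let $G=\operatorname{Pic}^0W$, which parametrizes line bundles of degree zero on each component. It is a smooth connected group of dimension $h^1(\OO_W)=1$, and it is affine because the components are rational \cite[\S\S8.4, 9.2]{BLR}. So $G$ is $\mathbb G_a$ or $\mathbb G_m$.

Identify $D$ with the completed local ring of the compactification $\mathbb P^1\supset G$ at a boundary point. The resulting point of $G(K)$ is a line bundle $\eta$ on $W_K$. Translations fix the boundary point. Hence each $\xi\in G(k)$ gives a $k$-automorphism $\sigma_\xi$ of $D$ with
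\begin{equation}\label{eq:twist}
\eta\otimes\xi\cong\sigma_\xi^*\eta.
\end{equation}

A pure one-dimensional sheaf with $\chi=0$ is \emph{semistable} (resp.\ \emph{stable}) if its nonzero proper subsheaves have $\chi\leq0$ (resp.\ $\chi<0$). The proof of Lemma \ref{lem:W}(3) works over any extension of $k$, and shows that $\OO_W$ is stable there. Twisting by a point of $G$ preserves Euler characteristics, so all line bundles in $G$ are stable.

By Lemma \ref{lem:W}(1), a pure one-dimensional sheaf on $W$ has the same saturated subsheaves over $\OO_W$ as over $\OO_Y$. Likewise $j_*$ is fully faithful on such sheaves. So distinct points of $G$ give nonisomorphic stable sheaves on $Y$, with only scalar endomorphisms.

\begin{proposition}\label{prop:N}
There is a $D$-flat sheaf $\LL$ on $W_D$ with generic fibre $\eta$ such that $j_*\LL=\Phi_D(N)$ for a $D$-family $N$. The module $N_K$ is absolutely simple, and $\rr N\neq0$.
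\end{proposition}

\begin{proof}
By Langton's theorem \cite[Theorem 2.B.1]{HL}, $\eta$ has a flat extension $\LL$ with semistable closed fibre $\LL_0$. Two semistable limits of one sheaf have the same stable factors, because the moduli space is separated \cite[\S4.3]{HL}. So \eqref{eq:twist} shows that $G(k)$ permutes the stable factors of $\LL_0$. Let $M$ be one of them. Since $G(k)$ is infinite, $M\otimes\xi\cong M$ for some nontrivial $\xi$.

We claim that $M$ is a sheaf on a scheme $W'\neq W$ as in Lemma \ref{lem:W}(3). This is clear if $M$ has nonzero annihilator. Otherwise each generic stalk of $M$ is faithful over an artinian Gorenstein ring, so it contains a free module of rank one. Its length is at most that of the stalk of $\LL_0$, which equals that of $\OO_W$. Hence $M$ is generically invertible, and $\mathcal End(M)=\OO_{W'}$ for a partial normalization $W'$. The sheaf $\OO_{W'}\otimes\xi$ has a nonzero section and $\xi$ does not, so $W'\neq W$.

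A nonzero section of $M$ would generate a quotient of $\OO_{W'}$, which has $\chi>0$. This contradicts stability, so $M$ is acyclic. Lemma \ref{lem:acyclic} gives $j_*M\in\FF$. Therefore $j_*\LL_0\in\FF$, and Lemma \ref{lem:families} provides $N$.

A submodule of $N_K$ meets $N$ in a subfamily with free quotient, and so gives a subsheaf of $j_*\eta$ with $\chi=0$. Thus $N_K$ is simple. It is absolutely simple because $\End(N_K)=\End(j_*\eta)=K$. If $\rr N=0$, then $j_*\eta\cong S_i\otimes K$ for some $i$. This would force $W=C_i$, which has genus zero.
\end{proof}

\begin{lemma}\label{lem:triangular}
Let $\NN$ be a vector bundle on $W$ which is trivial on every reduced component. Then $\NN$ is an iterated extension of line bundles in $G(k)$.
\end{lemma}

\begin{proof}
Choose a component $C_i$, along which $W$ is nonreduced if possible. The ideal $\mathcal Hom(\OO_{C_i},\OO_W)\cong\omega_{C_i}$ defines a curve $W'\subset W$ of genus zero with $\chi(\OO_{W'})=1$. Thus $H^0(\OO_{W'})=k$.

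Let $C_l$ be a component of $W'$. The kernel of $\OO_{W'}\to\OO_{C_l}$ is acyclic, and by Lemma \ref{lem:acyclic} it stays acyclic after tensoring with $\NN$. So a basis of sections of $\NN|_{C_l}$ lifts to $W'$. Its determinant vanishes nowhere, as $W'$ is connected and all degrees are zero. Hence $\NN|_{W'}$ is trivial.

If $W$ is nonreduced, the ideal $\omega_{C_i}$ has square zero. Then $\NN$ is given by a cocycle $1+\epsilon A$, where $\epsilon$ represents a generator of $H^1(\omega_{C_i})$ and $A$ is a constant matrix.

If $W$ is reduced, it is glued from $W'$ and $C_i$ along a scheme $\Delta$ of length two. Then $\NN$ is glued from trivial bundles by a matrix over $\OO_\Delta$, which we may take to be the identity at one point. It again has the form $1+\epsilon A$, where now $\epsilon$ spans the ideal of that point.

In either case a constant change of basis makes $A$ triangular. The resulting line bundle subquotients are trivial on every component.
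\end{proof}

\section{The threefold case}\label{sec:three}

From now on $Y$ is a smooth threefold and $C$ is crepant.

\subsection{Linear growth and contractions}

\begin{theorem}\label{thm:rational}
If $\Jdim\Lambda<2$, then $C$ has rational neighbourhood.
\end{theorem}

Before giving the proof, we deduce Theorem A.

\begin{corollary}\label{cor:main}
The curve $C$ has a birational contraction if and only if $\Jdim\Lambda\leq1$, and if and only if $\Jdim\Lambda<2$. The contraction collapses a divisor onto a curve exactly when $\Jdim\Lambda=1$.
\end{corollary}

\begin{proof}
For any contraction $f:X\to\Spec R$, the scheme $X$ is regular and integral of dimension three. So $R$ is a normal domain of dimension at least two.

Suppose $\Jdim\Lambda<2$. Theorems \ref{thm:rational} and \ref{thm:PI} give a rational contraction with $\dim\Sigma<2$. Then $f$ is generically finite. It is birational because $R=H^0(\OO_X)$.

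Conversely, let $f$ be birational. By adjunction $\omega_X$ has degree zero on each $C_i$, so $\omega_X^{-1}$ is $f$-nef and $f$-big. The relative Kawamata--Viehweg theorem says that $H^1(\omega_X\otimes L)=0$ for such line bundles $L$, and it holds over complete local rings of equal characteristic zero \cite{Murayama}. Hence $f$ is rational. Since $R$ is normal of dimension three, $\dim\Sigma\leq1$, with equality exactly when a divisor is collapsed. Proposition \ref{prop:finite} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rational}}
Suppose that $\Jdim\Lambda<2$ and that the neighbourhood is not rational. Keep the notation of Section \ref{sec:one}, and put $E=j_*\eta$. The family $N$ of Proposition \ref{prop:N} satisfies the hypotheses of Proposition \ref{prop:growth}. We suppress extension of scalars on the $S_i$.

\begin{lemma}\label{lem:orthogonal}
For every $i$ we have $\Ext^*(E,S_i)=0$.
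\end{lemma}

\begin{proof}
Let $E_t$ and $E_{t'}$ be the two base changes of $E$ to $K'$. Lemma \ref{lem:families} and Proposition \ref{prop:growth}(1) give $\Ext^1(E_t,E_{t'})=0$. By Serre duality
$$\Ext^2(E_t,E_{t'})^*\cong\Ext^1(E_{t'},E_t\otimes\omega_Y).$$
Since $j^*\omega_Y\in G(k)$, equation \eqref{eq:twist} shows that an automorphism of $k[[t,t']]$ carries the pair $(E_t,E_{t'})$ to $(E_{t'},E_t\otimes\omega_Y)$. Hence $\Ext^2(E_t,E_{t'})=0$ as well.

The sheaves $E$ and $S_i$ are stable and nonisomorphic, and $S_i\otimes\omega_Y\cong S_i$. So $\Hom(E,S_i)=\Ext^3(E,S_i)=0$. As $E$ is supported in codimension two, its derived restriction to $C_i$ has rank and degree zero. Thus $\chi(E,S_i)=0$, and
$$\dim\Ext^1(E,S_i)=\dim\Ext^2(E,S_i)=\dim\Ext^1(S_i,E).$$

Suppose this number is positive, and choose a nonsplit sequence
$$0\to E_{t'}\to B\to S_i\to0.$$
Because $\Ext^2(E_t,E_{t'})=0$, a nonzero class in $\Ext^1(E_t,S_i)$ lifts to $\Ext^1(E_t,B)$. This gives a sheaf with factors $(E_{t'},S_i,E_t)$ in which neither consecutive extension splits. By Lemma \ref{lem:families}, this contradicts Proposition \ref{prop:growth}(1).
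\end{proof}

\begin{lemma}\label{lem:conormal}
The map $j$ embeds $W$ as a local complete intersection. Its conormal bundle $\NN$ is trivial on every $C_i$.
\end{lemma}

\begin{proof}
The derived restriction of $E$ to $C_i$ is the sum of its shifted cohomology sheaves, because $\mathbb P^1$ is a smooth curve. By Lemma \ref{lem:orthogonal}, each of these sheaves has $\Ext^*(-,\OO(-1))=0$. So every $\mathcal Tor_a(E,\OO_{C_i})$ is a trivial vector bundle on $C_i$, possibly zero.

Take $a=0$. A component meeting $j(W)$ is then contained in it, so $j(W)=C$. The bundles $E\otimes\OO_{C_i}$ have rank one by Lemma \ref{lem:W}(1). Locally on $Y_K$ the sheaf $E$ is isomorphic to $j_*\OO_{W_K}$. Thus the nonempty fibres of $j$ have length one, and $j$ is a closed immersion.

A Gorenstein subscheme of codimension two in a smooth variety is a local complete intersection, so $\NN$ is locally free of rank two. Taking $a=1$, we find that $\eta\otimes\NN|_{C_i}\cong\mathcal Tor_1(E,\OO_{C_i})$ is trivial. Hence so is $\NN|_{C_i}$.
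\end{proof}

Let $J$ be the ideal of $W$, and let $h$ be the integer of Proposition \ref{prop:growth}(2). Extend $\eta$ to a line bundle $\tilde\eta$ on the subscheme of $Y_K$ defined by $J^{h+1}$. The layers of its $J$-adic filtration are the translates
$$\eta,\quad\eta\otimes\NN,\quad\dots,\quad\eta\otimes\operatorname{Sym}^h\NN.$$
By Lemmas \ref{lem:conormal} and \ref{lem:triangular}, the sheaf $\tilde\eta$ is an iterated extension of sheaves $\eta\otimes\xi\cong\sigma_\xi^*\eta$. By Lemma \ref{lem:families} it is the generic fibre of $\Phi_D(M)$, where $M$ is an iterated extension of twists of $N$. Then $\pp^hM=0$, so Lemma \ref{lem:ann} gives $J^h\tilde\eta=0$. But $J^h\tilde\eta=\eta\otimes\operatorname{Sym}^h\NN$ is nonzero. This contradiction proves Theorem \ref{thm:rational}. \qed

\begin{example}
Linear growth can sometimes be read from the leading terms of the relations. Following \cite{BW2}, glue two copies of $\mathbb A^3$ by
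$$(a,v,w)\longmapsto\Big(a^{-1},\ a^{-1}v,\ a^3w+(a^2+a^{-1})v^2+\sum_{p+q\geq4}\lambda_{pq}a^{2-q}v^{p+q-1}\Big),$$
where $p,q\geq0$ and finitely many $\lambda_{pq}$ are nonzero. The curve $v=w=0$ has normal bundle $\OO(-3)\oplus\OO(1)$. By \cite{BW2}, its deformation algebra has generators $x,y$ and two relations with leading terms $x^2$ and $y^2$. Thus $\dim\rr^n/\rr^{n+1}\leq2$, and Corollary \ref{cor:main} contracts the curve for every choice of the $\lambda_{pq}$. When they all vanish, the two alternating words of each length survive. Then $\Jdim\Lambda=1$, and the contraction collapses a divisor.
\end{example}

\begin{thebibliography}{99}

\bibitem{Artin} M. Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962).

\bibitem{BB1} A. Bodzenta and A. Bondal, \emph{Categorifying non-commutative deformations}, arXiv:2004.03084.

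\bibitem{BB2} A. Bodzenta and A. Bondal, \emph{Flops and spherical functors}, Compos. Math. \textbf{158} (2022).

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BW1} G. Brown and M. Wemyss, \emph{Local normal forms of noncommutative functions}, arXiv:2111.05900.

\bibitem{BW2} G. Brown and M. Wemyss, \emph{Derived deformation theory of crepant curves}, arXiv:2310.06133.

\bibitem{BW3} G. Brown and M. Wemyss, \emph{Noncommutative singularity theory}, arXiv:2410.21500.

\bibitem{BW4} G. Brown and M. Wemyss, \emph{The classification of smooth 3-fold flops}, arXiv:2610.31073.

\bibitem{Clemens} H. Clemens, \emph{The infinitesimal Abel--Jacobi mapping and moving the $\OO(2)+\OO(-4)$ curve}, Duke Math. J. \textbf{59} (1989).

\bibitem{DW} W. Donovan and M. Wemyss, \emph{Contractions and deformations}, Amer. J. Math. \textbf{141} (2019).

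\bibitem{Gabriel} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962).

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III$_1$}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{Hermes} S. Hermes, \emph{Minimal model of Ginzburg algebras}, J. Algebra \textbf{459} (2016).

\bibitem{HK} Z. Hua and B. Keller, \emph{Cluster categories and rational curves}, Geom. Topol. \textbf{28} (2024).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Jimenez} J. Jim\'enez, \emph{Contraction of nonsingular curves}, Duke Math. J. \textbf{65} (1992).

\bibitem{Kawamata} Y. Kawamata, \emph{On multi-pointed non-commutative deformations and Calabi--Yau threefolds}, arXiv:1512.06170.

\bibitem{KL} G. Krause and T. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised ed., Amer. Math. Soc., 2000.

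\bibitem{Laufer} H. Laufer, \emph{On minimally elliptic singularities}, Amer. J. Math. \textbf{99} (1977).

\bibitem{MH} M. Morse and G. Hedlund, \emph{Symbolic dynamics}, Amer. J. Math. \textbf{60} (1938).

\bibitem{Murayama} T. Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, arXiv:2101.10397.

\bibitem{Reid} M. Reid, \emph{Minimal models of canonical 3-folds}, Adv. Stud. Pure Math. \textbf{1} (1983).

\bibitem{Rowen} L. Rowen, \emph{Some results on the center of a ring with polynomial identity}, Bull. Amer. Math. Soc. \textbf{79} (1973).

\bibitem{SSW} L. Small, J. T. Stafford and R. Warfield, \emph{Affine algebras of Gelfand--Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. \textbf{97} (1985).

\bibitem{Toda} Y. Toda, \emph{Moduli stacks of semistable sheaves and representations of Ext-quivers}, arXiv:1710.01841.

\bibitem{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004).

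\bibitem{Wemyss} M. Wemyss, \emph{The taming of 3-fold flops}, arXiv:2610.31079.

\bibitem{Zerger} T. Zerger, \emph{Contraction criteria for reducible rational curves with components of length one in smooth complex threefolds}, Pacific J. Math. \textbf{212} (2003).

\end{thebibliography}

\end{document}
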